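\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Qbar}{\bar{\Q}}
\newcommand{\leg}[2]{\bigl(\tfrac{#1}{#2}\bigr)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Heegner Points on Twists of $X(p)$]
{Heegner Points on Twists of $X(p)$ \\ and the Generalized Fermat Equation $x^3+D^2y^4+z^n=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
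Let $E_0/\Q$ be an elliptic curve with complex multiplication, and let $p$ be inert in the CM field. Heegner points impose a relation on the $\ell$-adic logarithms of the rational points on the twists of $X(p)$ attached to $E_0$. We use this relation to eliminate both CM cases of the equation $a^2+b^3=c^p$ for every prime $p\ge 11$. We then extend the theorem of Siksek and Stoll on $x^3+y^4+z^5=0$ to the equation $x^3+D^2y^4+z^n=0$, which we solve for every $n\ge5$ when $D$ lies in an explicit infinite family, and for every $n\ge 6$ when $D$ lies in a set of density one.
\end{abstract}
\maketitle

%======================================================================
\section{Introduction}

Let $p\ge 11$ be a prime and let $E_0/\Q$ be an elliptic curve with complex multiplication (CM) by a field $K$. The curves $E/\Q$ with $E[p]\cong E_0[p]$ give rational points on two twists of the modular curve $X(p)$. The modular method often requires these points, since trivial solutions of Diophantine equations tend to give CM Frey curves. If $p$ splits in $K$, then $E$ has CM by \cite{BPR}, \cite{BDMTV}. If $p$ is inert, Mazur's method \cite{Ma} needs a quotient of the Jacobian of rank zero. Darmon and Merel \cite{DM} find one when $E$ has a rational isogeny of small degree, and Studnia \cite{St} studies the twisted Jacobians from this point of view. In general the CM case remains an obstacle, and is removed only under a conjecture on Galois images; see \cite{CPV}.

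In this paper we work with quotients of rank one. By a theorem of Kolyvagin type \cite{Ne}, a suitable component of a rational point is a multiple of the same component of a Heegner point. For two particular curves $E_0$, both points lie in a single supersingular residue disc, where their logarithms can be compared uniformly in $p$. This is a form of Chabauty's method. Rank one quotients were used earlier by Dogra and Le Fourn \cite{DL}, to prove finiteness in quadratic Chabauty.

Our application is to the generalized Fermat equation
\begin{equation}\label{eqn:main}
x^3+D^2y^4\pm z^n=0,
\end{equation}
where $D$ is a positive integer. We call a solution \emph{primitive} if $x$, $Dy$, $z$ are coprime, and \emph{non-trivial} if $xyz\ne0$. Siksek and Stoll \cite{SS} proved that there are no non-trivial primitive solutions for $D=1$, $n=5$. Other signatures with pairwise coprime exponents have been treated recently in \cite{Cho}, \cite{Chi}. Moreover, Chiba \cite[\S1.3]{Chi} reports that OpenAI released a formal proof of Beal's conjecture in December 2026. This settles \eqref{eqn:main} for all $n\ge3$ when $D$ is a square. We have not seen that proof and do not use it.

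Beal's conjecture does not cover \eqref{eqn:main} when $D$ is not a square. Putting $a=Dy^2$ and $b=x$ leads instead to
\begin{equation}\label{eqn:23n}
a^2+b^3=\pm c^n .
\end{equation}
This has been solved for $n=7$ by Poonen, Schaefer and Stoll \cite{PSS} and for a few composite $n$. The closest work to ours is that of Freitas, Naskr\k{e}cki and Stoll \cite{FNS}, refined in \cite{FK}, \cite{FMS}. They solve the case $n=11$ under GRH. For prime $n=p\ge11$ they show that the Frey curve is, up to twist, $p$-congruent to one of seven curves. Two of these, $27a1$ and $288a1$, come from trivial solutions and have CM. We remove both.

\begin{thm}\label{thm:23p}
Let $p\ge11$ be prime and let $a^2+b^3=c^p$ with $a,b,c$ non-zero and coprime. Then no quadratic twist of $Y^2=X^3+3bX-2a$ has $p$-torsion isomorphic to that of $27a1$ or $288a1$.
\end{thm}

Our main result is the following.

\begin{thm}\label{thm:main}
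Equation \eqref{eqn:main} has no non-trivial primitive solutions in each of the following cases.
\begin{enumerate}
\item[(a)] $n\ge5$, $9\mid D$, and every prime $q>5$ dividing $D$ is congruent to $11$, $13$, $17$ or $19$ modulo $20$.
\item[(b)] $n$ has a prime factor $p\ge11$, and $D$ is divisible by $7$, $9$ or $11$.
\item[(c)] $n$ has a prime factor $p\ge17$ with $p\equiv\pm7\pmod{24}$, and none of the Kronecker symbols $\leg{17}{D}$, $\leg{28}{D}$, $\leg{161}{D}$, $\leg{665}{D}$ equals $-1$.
\item[(d)] $n\ge6$, and $D$ lies outside a set of density zero that does not depend on $n$.
\end{enumerate}
\end{thm}

Part (a) gives the conclusion of Siksek and Stoll, in their signature $(3,4,5)$ and in every signature $(3,4,n)$ above it, for $D=18,27,45,54,\dots$. These $D$ lie in infinitely many square classes. Part (b) solves $x^3+49y^4+z^p=0$ for all primes $p\ge11$, and part (c) solves $x^3+4y^4+z^p=0$ for a quarter of all primes. Some condition on $D$ is needed, because $(-2)^3+3^2=1$. The statement one would most like is that this identity gives the only non-trivial primitive solutions of \eqref{eqn:23n} for prime $n\ge11$. We do not prove this, since our method does not determine the points belonging to the five curves without CM.

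Sections~\ref{S:heeg} and~\ref{S:log} develop the method, and Section~\ref{S:frey} deduces Theorem~\ref{thm:23p}. In Section~\ref{S:local} we extract congruence conditions on $a$ from the five remaining curves. Section~\ref{S:small} treats the small exponents. The computations, apart from those in the results we cite, can be checked by hand.

%======================================================================
\section{Heegner Points on Twists of $X(p)$}\label{S:heeg}

Let $p\ge11$ be prime. We treat two cases together.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$\ell$ & $E_0$ & $K$ & $\varpi\in\End(E_0)$ & image of $I_\ell$\\
\hline\hline
$3$ & $27a1:\ Y^2=X^3-432$ & $\Q(\sqrt{-3})$ & $\sqrt{-3}$ & $C_3\rtimes C_4$\\
$2$ & $288a1:\ Y^2=X^3+3X$ & $\Q(i)$ & $1+i$ & $Q_8$\\
\hline
\end{tabular}
\end{center}
The last column gives the action of inertia on $E_0[p]$; see \cite[\S3]{FNS}. This section and the next prove the following theorem.

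\begin{thm}\label{thm:cm}
Let $E/\Q$ be an elliptic curve with $E[p]\cong E_0[p]$. If $\ell=3$, suppose that $v_3(j(E))\ge3$. If $\ell=2$, suppose that $j(E)=27w_0^3$, where $w_0\in\Z_2$ and either $w_0\equiv4\pmod{64}$ or $w_0\equiv-8\pmod{32}$. Then $E$ has CM.
\end{thm}

If $p$ splits in $K$, then Galois acts on $E[p]$ through the normalizer of a split Cartan subgroup. This forces CM, by \cite{BPR} for $p\ne13$ and \cite{BDMTV} for $p=13$. We therefore assume that $p$ is inert and that $j(E)\ne j(E_0)$, and seek a contradiction.

Fix an embedding $\Qbar\subset\C_\ell$. Let $v$ be the valuation with $v(\ell)=1$, let $\fm$ be its maximal ideal, and let $\cW$ be the ring of Witt vectors of $\bar\F_\ell$. We write $O(t)$ for an element of valuation at least $v(t)$.

Let $X$ be the compactified modular curve of pairs $(E',\phi)$, where $\phi:E'[p]\cong\F_p^2$ is taken up to scalars. It is smooth over $\Z[1/p]$ and has two geometric components, each a copy of $X(p)$. The group $G=\PGL_2(\F_p)$ acts on $X$. This action is defined over $\Q$ and commutes with the Hecke correspondences $T_q$ for $q\ne p$.

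Fix a point $P_0=(E_0,\phi_0)$. It determines $\rho:G_\Q\to G$ with $\sigma P_0=\rho(\sigma)^{-1}P_0$. Let $C\subset G$ be the image of $(\OO_K/p)^\times$, which is cyclic of order $p+1$. Then $\rho$ takes values in the dihedral normalizer $N$ of $C$, and $\rho^{-1}(C)=G_K$. Let $\pi\in C$ be the image of $\varpi$. It has order $2$ if $\ell=3$ and order $4$ if $\ell=2$. Put
\[
\cP=\{R\in X(\Qbar):\ \sigma R\in\rho(\sigma)^{-1}\langle\pi^2\rangle R\ \text{ for all }\sigma\in G_\Q\}.
\]
Since $\pi$ is central in $N/\langle\pi^2\rangle$, it preserves $\cP$.

There is just one supersingular curve $\bar E$ over $\bar\F_\ell$, so $G$ permutes the supersingular points of $X(\bar\F_\ell)$ transitively. Let $s$ be the reduction of $P_0$ and let $\cD$ be its residue disc. The level structure at $s$ sends endomorphisms of $\bar E$ of degree prime to $p$ to elements of $G$. The stabilizer of $s$ is $\Sigma=\Aut(\bar E)/\pm1$, which is $S_3$ if $\ell=3$ and $A_4$ if $\ell=2$. Every $\ell$-isogeny from $\bar E$ has the same kernel as $\varpi$. Hence the Frobenius morphism $F$ of $X_{\F_\ell}$ sends $s$ to $\pi^{-1}s=\pi s$.

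\begin{lem}\label{lem:disc}
The set $\cP\cap\cD$ contains a point $P$ with $j(P)=j(E)$. It also contains a point $Q$ with CM by $K$, where $j(Q)=-2^{15}\cdot3\cdot5^3$ if $\ell=3$ and $j(Q)=66^3$ if $\ell=2$.
\end{lem}
\begin{proof}
Transporting $\phi_0$ to $E[p]$ gives a point $P$ with $\sigma P=\rho(\sigma)^{-1}P$. As $v(j(E))>0$, it reduces to $gs$ for some $g\in G$. Both $s$ and $gs$ are fixed by $\Sigma_0=\rho(I_\ell)$. This is $S_3$ or the Klein four-group, and is the only subgroup of $\Sigma$ of its order. So $g$ normalizes $\Sigma_0$.

The normalizer of $\Sigma_0$ is $\Sigma\cup\pi\Sigma$. Indeed, for $\ell=3$ all automorphisms of $\Sigma_0$ are inner and its centralizer is $\langle\pi\rangle$. For $\ell=2$ it is its own centralizer, so its normalizer has order at most $24$. Thus $P$ or $\pi^{-1}P$ lies in $\cD$.

If $\ell=3$, we obtain $Q$ in the same way from the curve $27a2$, which is $3$-isogenous to $E_0$. If $\ell=2$, divide $E_0$ by its two subgroups of order $2$ other than $\ker\varpi$. The two resulting points have $j=66^3$ and are interchanged by $\pi^2$. They therefore lie in $\cP$, and they reduce to $\pi s$. Apply $\pi^{-1}$ to either of them.
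\end{proof}

Next we choose a quotient of the Jacobian $J$ of $X$.

\begin{lem}\label{lem:form}
There is a system of Hecke eigenvalues $(\lambda_q)_{q\ne p}$ in $H^0(X_{\C_\ell},\Omega^1)$, without CM, such that
\begin{enumerate}
\item[(i)] each character of $C$ occurs at most once in its eigenspace;
\item[(ii)] the $\lambda_q$ generate an extension of $\cW[1/\ell]$ of degree prime to $\ell$;
\item[(iii)] $\lambda_2\not\equiv3\pmod\fm$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $C$ acts simply transitively on $\PP^1(\F_p)$. So (i) holds for any subrepresentation of a representation induced from a character of the Borel subgroup. For $p=11$ we take the newform of level $11$. Its eigenspace is the Steinberg representation, and $\lambda_2=-2$.

Let $p\ge17$. Put $\Gamma=\F_p^\times$ if $\ell=3$ and $\Gamma=\F_p^\times/\pm1$ if $\ell=2$, so that $\#\Gamma$ is prime to $\ell$. Let $\mu$ be a character of $\Gamma$ with $\mu^2\ne1$. A newform $f\in S_2(p,\mu^2)$ gives the system $\lambda_q=\mu(q)^{-1}a_q(f)$, whose eigenspace is the principal series attached to $(\mu,\mu^{-1})$. It has no CM. Indeed, the CM character would have conductor $p$, and would therefore equal $\mu^2$, which is even.

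The Eichler--Selberg trace formula \cite[Ch.~12]{CS} for $T_1$ and $T_2$ gives
\begin{multline*}
\sum_f(\lambda_2-3)=-\mu(2)-\mu(\tfrac12)-\sum_{x^2-x+2=0}\mu(x^2/2)-\frac12\sum_{x^2+1=0}\mu(x)\\
+\sum_{x^2+x+1=0}\mu(x)+\frac{11-p}{4}+\frac{3n_1-2n_2}{4}\,\mu(-1).
\end{multline*}
Here $x\in\F_p$, and $n_k$ is the number of roots of $x^2+k$. Recall that $p\equiv2\pmod3$ if $\ell=3$ and $p\equiv3\pmod 4$ if $\ell=2$. Modulo $\fm$, the right side is therefore $\sum_{x\in\Gamma}\Theta(x)\mu(x)$ for a function $\Theta:\Gamma\to\F_\ell$ supported on at most seven points. Since $p>7$, we have $\Theta(2)=-1$.

If this sum vanished for every $\mu$ with $\mu^2\ne1$, then $\Theta$ would be constant on the cosets of $\Gamma^2$. These have $(p-1)/2\ge8$ elements, so the sum is a unit for some $\mu$. The inertia group at $\ell$ permutes the corresponding forms $f$ and preserves $\lambda_2$ modulo $\fm$. Hence some orbit has length prime to $\ell$ and satisfies (iii).
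\end{proof}

Fix such a system. Let $\OO$ be the ring of integers of the field in (ii), and let $V\subset H^0(X_\OO,\Omega^1)$ be the eigenspace. Let $A/\Q$ be the corresponding simple quotient of $J$, with endomorphism field $M\subset\C_\ell$. We map $X$ to $J\otimes\Q$ by subtracting a cusp on the same component. By the Manin--Drinfeld theorem, this is independent of the cusp and commutes with $G$ and $G_\Q$. For a regular differential $\eta$, we write $\log_\eta$ for the associated $\ell$-adic logarithm, evaluated on points and divisors of $X$ through this map.

We need the following extension of the work of Kolyvagin and of Bertolini and Darmon \cite{BD}. It places no condition on the level or on the conductor of the point.

\begin{thm}[Nekov\'a\v{r} {\cite[Theorem 3.2]{Ne}}]\label{thm:nek}
Let $A$ be a simple quotient of $J$ without CM, and let $\alpha$ be a character of $G_K$ of finite order. Suppose that the image of some point of $X$ with CM by $K$ has non-zero $\alpha$-component in $(A(K^{\mathrm{ab}})\otimes\Q)\otimes_M\C_\ell$. Then the $\alpha$-eigenspace of this module has dimension one.
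\end{thm}

\begin{lem}\label{lem:rel}
Let $\eta\in V\otimes\C_\ell$ satisfy $g^*\eta=\chi(g)\eta$ for $g\in C$, where $\chi(\pi^2)=1$. Let $Z_1$, $Z_2$ be divisors supported on $\cP$, with $Z_1$ supported on points with CM by $K$. Then
\[
\log_\eta(Z_1)\log_\eta(gZ_2)=\log_\eta(gZ_1)\log_\eta(Z_2)\qquad\text{for all }g\in\rho(G_\Q).
\]
\end{lem}
\begin{proof}
We may assume that $\eta\ne0$. Let $e$ be the projector of $J(\Qbar)\otimes\C_\ell$ onto the component where $T_q$ acts by $\lambda_q$ and $C$ acts by $\chi$. Then $\log_\eta$ factors through $e$. By Lemma~\ref{lem:form}(i), this component is a single copy of $(A(\Qbar)\otimes\Q)\otimes_M\C_\ell$. The projection to it is a linear combination of homomorphisms $J\to A$ defined over $\Q$.

For $Z$ supported on $\cP$ we have $\sigma(eZ)=e\rho(\sigma)^{-1}Z$ for all $\sigma\in G_\Q$. In particular, $G_K$ acts on $eZ$ by $\alpha=(\chi\circ\rho)^{-1}$. If $eZ_1=0$, then $egZ_1=0$ and both sides vanish. Otherwise Theorem~\ref{thm:nek} gives $eZ_2=k\,eZ_1$ with $k\in\C_\ell$. Applying Galois gives $egZ_2=k\,egZ_1$, and the lemma follows.
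\end{proof}

%======================================================================
\section{Computing Logarithms}\label{S:log}

The completed local ring of $X_\cW$ at $s$ is the deformation ring $\cW[[u]]$ of $\bar E$. We take $u$ from the Legendre family if $\ell=3$ and from the Hesse family if $\ell=2$. Then
\begin{align}
\ell=3:&\quad j=\frac{64(u^2+3)^3}{(u^2-1)^2}=1728+64w^2, & w&=\frac{u(u^2-9)}{u^2-1};\label{eqn:j3}\\
\ell=2:&\quad j=27w^3, & w&=\frac{u(u^3+8)}{u^3-1}.\label{eqn:j2}
\end{align}
The group $\Sigma$ acts by the deck transformations of $j$. For $\ell=3$ it is generated by $\gamma(u)=(u-3)/(u+1)$, which lies in $C$, and $\iota(u)=-u$. For $\ell=2$ it is generated by multiplication by cube roots of unity and by $\iota(u)=(u+2)/(u-1)$. In the latter case we rescale $u$ by a cube root of unity so that $\iota=\pi^2$.

Call $\eta\in V\otimes\C_\ell$ \emph{integral} if it is a combination of elements of $V$ with integral coefficients. On $\cD$ we then have
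\[
\eta=\sum_{n\ge1}c_n(\eta)u^{n-1}du,\qquad \log_\eta=\text{constant}+\sum_{n\ge1}c_n(\eta)\frac{u^n}{n},
\]
with all $c_n(\eta)$ integral.

\begin{lem}\label{lem:frob}
There is a sign $\varepsilon$ such that $c_\ell(\eta)\equiv\varepsilon\lambda_\ell\,c_1(\pi^*\eta)\pmod\ell$ for all integral $\eta$.
\end{lem}
\begin{proof}
The Eichler--Shimura relation gives $\lambda_\ell\eta\equiv F_*\eta\pmod\ell$. So $F_1=\pi^{-1}F$ fixes $s$ and satisfies $F_{1*}\eta\equiv\lambda_\ell\pi^*\eta$. Since $j\circ F_1=j^\ell$, we have $F_1(u)=g(u^\ell)$ for some $g\in\Sigma$. If $\ell=2$, then $F_1$ commutes with $\iota$, so $g\in\Sigma_0$. In both cases $g'(0)=\pm1$ on the special fibre. Finally, the trace along $u\mapsto u^\ell$ sends $\sum c_nu^{n-1}du$ to $\sum c_{\ell n}u^{n-1}du$.
\end{proof}

\begin{lem}\label{lem:indep}
The linear forms $c_1$ and $c_1\circ\pi^*$ on $V\otimes\bar\F_\ell$ are linearly independent.
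\end{lem}
\begin{proof}
On each component of $X$, a canonical divisor has degree $(\frac16-\frac1p)\#\PSL_2(\F_p)$, and there are $\#\PSL_2(\F_p)/\#\Sigma$ supersingular points. Suppose $c_1=0$. By transitivity, every element of $V\otimes\bar\F_\ell$ vanishes at all these points. If $\ell=2$ it vanishes doubly, by Lemma~\ref{lem:frob}. This gives too many zeros, so $c_1\ne0$.

Write $gc_1$ for $c_1\circ g^*$. If $\ell=2$, then $\Sigma=A_4$ acts on $c_1$ by a non-trivial cubic character. It acts on $\pi c_1$ by the inverse character, because $\langle\Sigma,\pi\rangle=S_4$. The two forms are therefore independent.

Let $\ell=3$, so that $\gamma c_1=c_1$ and $\iota c_1=-c_1$. Lift $\iota$ to $i\in\Aut(\bar E)$, and let $h\in G$ be the image of $1+i$. The three $2$-isogenies from $\bar E$ are permuted cyclically by $\gamma$, and one of them is $1+i$. Applying $T_2$ to the tangent vector at $s$ thus gives
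\[
\lambda_2c_1=k(1+\gamma+\gamma^2)hc_1
\]
for a scalar $k$. As $\varpi$ anticommutes with $i$, we have $\pi h=h\iota\pi$; also $\pi\gamma=\gamma\pi$. If $\pi c_1=\pm c_1$, then applying $\pi$ to the display gives $\lambda_2c_1=-\lambda_2c_1$. This contradicts Lemma~\ref{lem:form}(iii).
\end{proof}

Write $C=C'\times\langle\tau\rangle$, where $\langle\tau\rangle$ is the Sylow $\ell$-subgroup. Choose $\tau$ and a power $m$ of $\ell$ so that $\tau^m=\gamma$ if $\ell=3$, and $\tau^m=\pi$ if $\ell=2$. The next lemma limits the precision lost in passing to an eigenvector of $C$.

\begin{lem}\label{lem:loss}
Let $\zeta$ be a primitive $\ell m$-th root of unity, and let $\psi:V\to\OO$ be linear and non-zero modulo $\fm$. Then there is an eigenvector $\eta_0\in V$ of $C'$ such that
\[
\eta_1=\sum_{k=0}^{m-1}\zeta^{-k}(\tau^k)^*\eta_0\qquad\text{satisfies}\qquad v(\psi(\eta_1))<\frac1{\ell-1}.
\]
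\end{lem}
\begin{proof}
The lattice $V$ is the direct sum of its $C'$-eigenspaces, so we can choose $\eta_0$ with $\psi(\eta_0)$ a unit. Then $\psi(\eta_1)=\sum_{k<m}\beta_k(\zeta^{-1}-1)^k$, where $\beta_k\in\OO$ and some $\beta_k$ is a unit. We have $v(\zeta^{-1}-1)=1/((\ell-1)m)$, and the ramification index of $\OO$ is prime to $m$. The non-zero terms therefore have distinct valuations. The least of these is below $1/(\ell-1)$.
\end{proof}

\subsection{The case $\ell=3$}
By \eqref{eqn:j3} we have $w(Q)^2=-3\cdot253^2$. Choose $r=\sqrt{-3}$ so that $w(Q)=-253r$, and put $\omega=(-1-r)/2$. Define $S_n=\sum_{k=0}^2\omega^{-k}(\gamma^ku)^n$. Direct calculation gives
\[
S_0=0,\qquad S_1=\frac{(u-r)(u+r)^2}{u^2-1},\qquad S_2=(w-r)S_1 .
\]
The $\gamma^ku$ are the roots of $U^3-wU^2-9U+w$. Hence $S_n=s_n(w)S_1$, where
\[
s_0=0,\quad s_1=1,\quad s_2=w-r,\quad s_{n+3}=ws_{n+2}+9s_{n+1}-ws_n .
\]

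Suppose $w=r\beta$ with $\beta$ integral. By induction, $v(s_n)\ge\frac12\lceil(n-1)/3\rceil$. This shows that $s_n/n=O(r)$ unless $n=1,3,6,9$. The recurrence also gives $s_3=w^2-rw+9$ and, in turn,
\begin{gather*}
s_4=-w+O(r^3),\quad s_5=w(r-2w)+O(r^4),\quad s_6=2rw^2+O(r^5),\\
s_7=w^2+O(r^4),\quad s_8=-rw^2+O(r^5),\quad s_9=O(r^6).
\end{gather*}
Therefore, for any integral coefficients $c_n$,
\begin{equation}\label{eqn:Phi}
\Phi(w):=\sum_{n\ge1}c_n\frac{s_n(w)}n=c_1-\beta(\beta-1)c_3+O(r).
\end{equation}

Fix a sign $\pm$. By Lemma~\ref{lem:indep}, we can apply Lemma~\ref{lem:loss} with $\psi=c_1\pm c_1\circ\pi^*$ and $\zeta^m=\omega$. Write $c_n=c_n(\eta_1)$. Since $\pi\in C'$, we get $\pi^*\eta_1=\pm\eta_1$ and $v(c_1)<v(r)$. Lemma~\ref{lem:frob} gives $c_3\equiv\pm\varepsilon\lambda_3c_1\pmod3$.

The differential $\eta=\sum_{k=0}^2\omega^{-k}(\gamma^k)^*\eta_1$ is an eigenvector of $C$. The constants of integration cancel, so $\log_\eta=S_1(u)\Phi(w)$ on $\cD$. Put $t=(u-r)/(u+r)$, so that $S_1(-u)=-tS_1(u)$. The function $S_1$ is non-zero at $P$ and $Q$, because $j\ne0$ there. Lemma~\ref{lem:rel} with $Z_1=Q$, $Z_2=P$ and $g=\iota$ now reads
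\[
t(P)\,\Phi(-w(P))\,\Phi(w(Q))=t(Q)\,\Phi(w(P))\,\Phi(-w(Q)).
\]

We have $v(w(P))\ge3/2$ and $253\equiv1\pmod3$. By \eqref{eqn:Phi}, $\Phi(w(Q))=c_1+c_3+O(r)$, while the other three values of $\Phi$ are $c_1+O(r)$. Also $v(u(Q))=1/6$, so $t(Q)\equiv1\pmod\fm$. It follows that
\[
t(P)^{-1}\equiv1\pm\varepsilon\lambda_3\pmod\fm .
\]
This holds for both signs, so $t(P)^{-1}\equiv1\pmod\fm$. On the other hand, $v(j(P))\ge3$ gives $v(u(P))\ge1/2$. Hence $t(P)^{-1}-1=2r/(u(P)-r)$ does not lie in $\fm$. This contradiction proves Theorem~\ref{thm:cm} for $\ell=3$.

\subsection{The case $\ell=2$}
The function $\xi=u+\iota u=(u^2+2)/(u-1)$ is a parameter on $\cD/\iota$, and $u\cdot\iota u=\xi+2$. Choose $\kappa\in\Sigma_0\setminus\langle\iota\rangle$, and put $\xi'=\xi\circ\kappa$ and $S=\xi-\xi'$. From \eqref{eqn:j2} we get $w=(\xi^2-4)/(\xi+1)$, and so
\[
\xi+\xi'=w,\qquad \xi\xi'=-w-4,\qquad S^2=w^2+4w+16 .
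\]

We claim that
\begin{equation}\label{eqn:w}
w(P_0)=4,\qquad w(Q)=22,\qquad w(P)=w_0 .
\end{equation}
The first equality holds because $\iota$ fixes $P_0$, so that $u(P_0)=1\pm\sqrt3$. The other two hold up to a cube root of unity $\theta$. On a point of $\cP\cap\cD$, inertia multiplies $S$ by the quadratic character of $K$. Thus $-S^2$ is a square in $\cW[1/2]$.

Suppose $\theta\ne1$. For $Q$ we have $S^2/4\equiv\theta^2(1+2\theta^2)\pmod4$. For $P$ with $w_0\equiv-8\pmod{32}$ we have $S^2/16\equiv1+2\theta\pmod 4$. For $P$ with $w_0\equiv4\pmod{64}$ we have $S^2=(w_0^3-64)/(\theta w_0-4)$, where $w_0\ne4$. In every case $S^2$ lies in $\Q_2^\times\sqrt{-3}$ up to squares. But a unit $\equiv1\pmod2$ of $\cW$ is a square exactly when it is $\equiv1\pmod4$. So $\Q_2^\times\sqrt{-3}$ contains no square, and \eqref{eqn:w} follows.

Put $\psi=(c_1+c_2)\circ(1-\pi^*)$. Since $c_1\circ\iota^*\equiv c_1\pmod 2$, Lemma~\ref{lem:frob} gives
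\[
\psi\equiv(1+\lambda_2)(c_1+c_1\circ\pi^*)\pmod 2 .
\]
This is non-zero modulo $\fm$, by Lemmas \ref{lem:form} and~\ref{lem:indep}. Take $\eta_1$ from Lemma~\ref{lem:loss}, and put $\eta_2=(1-\pi^*)\eta_1$ and $\eta=(1+\iota^*)\eta_2$. Then $\eta$ is an eigenvector of $C$, with $\pi^*\eta=-\eta$.

On $\cD$ we have $\eta=\sum d_n\xi^{n-1}d\xi$. This series is the trace of $\eta_2$ along $u\mapsto\xi$, so the $d_n$ are integral. Differentiating
\[
\sum_{n\ge1}\bigl(u^n+(\iota u)^n\bigr)\frac{Z^n}n=-\log\bigl(1-\xi Z+(\xi+2)Z^2\bigr)
\]
with respect to $\xi$ at $\xi=0$ gives $(Z-Z^2)/(1+2Z^2)$. Hence $d_1\equiv\psi(\eta_1)\pmod2$.

The map $F_1$ from the proof of Lemma~\ref{lem:frob} descends to $\xi\mapsto\xi^2$ or to $\xi\mapsto\xi^2/(1+\xi^2)$. Its square is $\xi\mapsto\xi^4$ in either case. By transitivity of traces, $F_{1*}$ multiplies $\sum d_n\xi^{n-1}d\xi$ by $\lambda_2$ modulo $2$. Thus $d_2\equiv\lambda_2d_1$ and $d_4\equiv\lambda_2^2d_1\pmod2$. As $1+\lambda_2$ is a unit,
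\begin{equation}\label{eqn:delta}
\delta:=v(d_1)=v(d_1+d_2)=v(d_1+d_4)<1 .
\end{equation}

Put $L_\pm(R)=\log_\eta(R)\pm\log_\eta(\kappa R)$. Lemma~\ref{lem:rel} gives
\begin{equation}\label{eqn:rel2}
L_+(Q-P_0)\,L_-(P-P_0)=L_-(Q-P_0)\,L_+(P-P_0).
\end{equation}
On $\cD$ we have
\[
L_+=d_0+\sum_{n\ge1}d_n\frac{p_n(w)}n,\qquad L_-=S\sum_{n\ge1}d_n\frac{b_n(w)}n,
\]
where $d_0$ is a constant, $p_n=\xi^n+\xi'^n$ and $b_n=(\xi^n-\xi'^n)/S$. Both sequences satisfy the recurrence $y_{n+2}=wy_{n+1}+(w+4)y_n$.

First let $w=4\beta$ with $\beta$ integral. Then $p_n\in2^{n+1}\Z[\beta]$ and $b_n\in2^{n-1}\Z[\beta]$. Also $p_2/2=8\beta^2+4\beta+4$ and $b_2=4\beta$. Therefore
\begin{equation}\label{eqn:near}
L_+=d_0+4\bigl(d_1\beta+d_2(\beta+1)+2B_1(\beta)\bigr),\qquad L_-=S\bigl(d_1+2B_2(\beta)\bigr),
\end{equation}
where $B_1$, $B_2$ are power series with integral coefficients tending to $0$. Since $S(P_0)^2=48$, we get $L_+(P_0)=d_0+O(4)$ and $L_-(P_0)=O(4)$.

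Next let $w=22$. Then $v(S)=1$, $v(p_n)\ge\lceil n/2\rceil$ and $v(b_n)\ge\lfloor n/2\rfloor$. Moreover
\[
p_1=b_2=22,\quad p_2=8\cdot67,\quad p_4=8\cdot35743,\quad b_4=16\cdot737,
\]
and $p_8=p_4^2-2\cdot26^4$ is divisible by $32$. It follows that
\[
L_+(Q-P_0)=2(d_1+d_4)+O(4),\qquad L_-(Q-P_0)=S(Q)(d_1+d_2)+O(4).
\]
By \eqref{eqn:delta}, both have valuation $1+\delta$. So \eqref{eqn:rel2} shows that $L_+(P-P_0)$ and $L_-(P-P_0)$ have equal valuations.

Put $\nu=(S(P)-S(P_0))/(w_0-4)$. From \eqref{eqn:near},
\[
\frac{L_+(P-P_0)}{w_0-4}=d_1+d_2+O(2),\qquad \frac{L_-(P-P_0)}{w_0-4}=\nu\bigl(d_1+O(2)\bigr)+O(2).
\]
By \eqref{eqn:delta}, these have equal valuations only if $v(\nu)=0$. However,
\[
\bigl(S(P)-S(P_0)\bigr)\bigl(S(P)+S(P_0)\bigr)=(w_0-4)(w_0+8),
\]
and the two factors on the left differ by an element of valuation $3$. The right side has valuation at least $7$, so both factors have valuation at least $3$ and one has valuation exactly $3$. If $w_0\equiv-8\pmod{32}$, this gives $v(\nu)\ge1$. If $w_0\equiv4\pmod{64}$, it gives $v(\nu)=-1$ or $v(\nu)\le-3$. This contradiction completes the proof of Theorem~\ref{thm:cm}.

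%======================================================================
\section{The Frey Curve}\label{S:frey}

Let $p$ be an odd prime and let $a^2+b^3=c^p$, where $a,b,c$ are non-zero and coprime. Changing the sign of $a$ only twists the curve below, so we take $a>0$. The Frey curve is
\[
E:\ Y^2=X^3+3bX-2a,\qquad \Delta=-1728c^p,\qquad j=\frac{1728b^3}{c^p}=1728-\frac{1728a^2}{c^p}.
\]
We write $E^{(d)}$ for its quadratic twist by $d$. Besides $27a1$ and $288a1$, we shall meet the following curves $W$. The table shows the traces $a_q(W)$ that we use.

\begin{center}
\begin{tabular}{|l|l|r|r|r|r|r|r|}
\hline
$W$ & equation & $a_5$ & $a_7$ & $a_{11}$ & $a_{17}$ & $a_{19}$ & $a_{23}$\\
\hline\hline
$54a1$ & $Y^2+XY=X^3-X^2+12X+8$ & & $-1$ & $-3$ & & & \\
$96a1$ & $Y^2=X^3+X^2-2X$ & & $-4$ & $4$ & $-6$ & & \\
$864a1$ & $Y^2=X^3-3X+6$ & $-1$ & $-3$ & $3$ & & $-6$ & \\
$864b1$ & $Y^2=X^3-24X+48$ & & $-3$ & $-6$ & & & $-6$\\
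$864c1$ & $Y^2=X^3+24X-16$ & & $1$ & $-2$ & $-6$ & & \\
\hline
\end{tabular}
\end{center}

\begin{thm}[Freitas, Naskr\k{e}cki and Stoll {\cite[\S\S2--3]{FNS}}]\label{thm:fns}
Let $p\ge11$. Then $E^{(d)}[p]\cong W[p]$ for some $d\in\{\pm1,\pm2,\pm3,\pm6\}$ and one of these seven curves $W$. Moreover:
\begin{enumerate}
\item[(i)] if $W=54a1$, then $a$ is odd and $d\equiv a\pmod4$;
\item[(ii)] $W=96a1$ exactly when $3\mid c$, and in that case $3\mid d$;
\item[(iii)] if $9\mid a$, then $W=288a1$;
\item[(iv)] if $W=288a1$, then $4\mid a$ or $b\equiv-2\pmod8$;
\item[(v)] if $W$ has conductor $864$, inertia acts on $W[p]$ through $Q_8$ at $2$ and through $C_3\rtimes C_4$ at $3$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:23p}]
Suppose a twist of $E$ is $p$-congruent to $W=27a1$ or $288a1$. Comparing inertia at the primes $\ge5$ shows that the twist is by one of the $d$ above.

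If $W=27a1$, then $3\nmid c$, so $v_3(j)\ge3$. If $W=288a1$, then $c$ is odd and $j=27w_0^3$ with $w_0=4b(a^2+b^3)^{-1/3}\in\Z_2$. The two alternatives in (iv) give $w_0\equiv4\pmod{64}$ and $w_0\equiv-8\pmod{32}$. In each case $E$ has CM, by Theorem~\ref{thm:cm}.

Then $j$ is an integer, so $c=\pm1$. By Euler's solution of $a^2+b^3=\pm1$, we have $(a,b)=(3,-2)$. This gives $j=-24^3$, which is not a CM invariant.
\end{proof}

%======================================================================
\section{Local Conditions}\label{S:local}

In this section $p\ge11$, so $W$ is one of the five curves in the table. Let $q\ge5$ be prime. By \cite[Proposition~3]{KO}, which allows $q=p$,
\begin{equation}\label{eqn:KO}
a_q(W)\equiv\begin{cases}a_q(E^{(d)}) & \text{if }q\nmid c,\\ \leg{-3ad}{q}(q+1)&\text{if }q\mid c\end{cases}\pmod p .
\end{equation}

Let $\cL(W,p)$ be the set of primes $q>3$ with $q\equiv3\pmod4$ and $p\nmid a_q(W)$.

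\begin{lem}\label{lem:div}
No prime in $\cL(W,p)$ divides $a$. Also, $a$ is not divisible by $7$, $9$ or $11$.
\end{lem}
\begin{proof}
If such a prime $q$ divided $a$, the reduction of $E^{(d)}$ would have $j=1728$ and trace $0$. This contradicts \eqref{eqn:KO}. The table shows that $7$ and $11$ lie in $\cL(W,p)$. Finally, $9\nmid a$ by Theorem~\ref{thm:fns}(iii).
\end{proof}

\begin{lem}\label{lem:sign}
Let $p\ge17$, and let $(q,t)$ be one of the pairs below. If $a_q(W)=\pm t$, then $\leg{ad}{q}=\pm1$, with the same sign.
\end{lem}
\begin{center}
\begin{tabular}{|c|c|c|l|}
\hline
$q$ & $t$ & $t^2-4q$ & pairs $(A,B)$\\
\hline\hline
$5$ & $1$ & $-19$ & $(3,2)$\\
$7$ & $1$ & $-27$ & $(0,5),\ (6,5)$\\
$7$ & $-3$ & $-19$ & $(1,6)$\\
$17$ & $-6$ & $-32$ & $(2,1),\ (6,15),\ (13,4)$\\
$19$ & $-6$ & $-40$ & $(2,5),\ (16,6)$\\
$23$ & $6$ & $-56$ & $(3,14),\ (10,19),\ (14,20),\ (17,17)$\\
\hline
\end{tabular}
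\end{center}
\begin{proof}
The last column lists non-isomorphic curves $Y^2=X^3+AX+B$ over $\F_q$ with trace $t$. By Deuring's theorem the lists are complete: their lengths are the sums of the class numbers of the orders containing the order of discriminant $t^2-4q$. In every entry, $-2B$ is a non-zero square. Twisting shows that $-2B$ is a non-square for every curve of trace $-t$.

If $q\nmid c$, then \eqref{eqn:KO} and Hasse's bound give $a_q(E^{(d)})=a_q(W)$. Since $E^{(d)}$ has $-2B=4ad^3$, the lemma follows in this case. If $q\mid c$ and the lemma fails, then $p$ divides $\leg{-3}q(q+1)+t$. In the six rows this number is $-5$, $9$, $5$, $-24$, $14$, $-18$, which is impossible.
\end{proof}

The next lemma is an instance of the symplectic method of \cite{HK}. The local criteria behind it are those of \cite{FNS}, \cite{FK}; we include the short argument.

\begin{lem}\label{lem:symp}
Let $p\equiv\pm7\pmod{24}$. If $W=864a1$ or $864b1$, then $3\nmid d$. If $W=864c1$, then $3\mid d$.
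\end{lem}
\begin{proof}
Let $\phi:E^{(d)}[p]\to W[p]$ be an isomorphism, and let $\ell=2$ or $3$. Over $\Qbar_\ell$ both curves reduce to $\bar E$. Inertia acts through two homomorphisms onto the unique subgroup $Q_8$ or $C_3\rtimes C_4$ of $\Aut(\bar E)$, and these have the same kernel. Every automorphism of this subgroup is conjugation by an endomorphism $\beta_\ell$ of $\bar E$ of degree $1$ or $\ell$. By Schur's lemma, $\phi$ is a scalar multiple of such a $\beta_\ell$.

Comparing Weil pairings shows that $\deg\beta_2\cdot\deg\beta_3$ is a square modulo $p$. As $\leg2p=1$ and $\leg3p=-1$, the map $\beta_3$ is an automorphism. Thus $I_3$ acts by the same character on the tangent spaces of the two reductions. This character is the reduction of $\sigma\mapsto\sigma(\Delta^{1/12})/\Delta^{1/12}$, up to a fixed inversion, so it determines $v_3(\Delta)$ modulo $4$. Now $v_3(\Delta)$ equals $3+6v_3(d)$ for $E^{(d)}$, and equals $3$, $3$, $5$ for $864a1$, $864b1$, $864c1$.
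\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b) and (c)]
A non-trivial primitive solution gives $a^2+b^3=c^p$ with $a=Dy^2$. Part (b) follows from Lemma~\ref{lem:div}.

For (c), note that the Jacobi symbols $\leg d{17}$, $\leg d{161}$ and $\leg d{665}$ all equal $(-1)^{v_3(d)}$. Here $161=7\cdot23$ and $665=5\cdot7\cdot19$. We apply Lemma~\ref{lem:sign} to each curve, and then Theorem~\ref{thm:fns} or Lemma~\ref{lem:symp}.
\begin{itemize}
\item For $54a1$ we get $\leg{ad}7=-1$ and $\leg d7=\leg{-4}a$. Hence $\leg{28}a=-1$.
\item For $96a1$ and $864c1$ we get $\leg{ad}{17}=1$ and $3\mid d$. Hence $\leg{17}a=-1$.
\item For $864a1$ we get $\leg{ad}{665}=-1$ and $3\nmid d$. Hence $\leg{665}a=-1$.
\item For $864b1$ we get $\leg{ad}{161}=-1$ and $3\nmid d$. Hence $\leg{161}a=-1$.
\end{itemize}
Since $a=Dy^2$, each conclusion contradicts the hypothesis on $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(d)]
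Every $n\ge6$ is divisible by a prime $p\ge11$ or by one of $6,7,8,9,10,15,25$. For these seven exponents, \eqref{eqn:23n} has finitely many primitive solutions. This is classical for $6$ and follows from \cite{DG} for the others. They therefore account for finitely many $D$.

Fix $W$. Each set $\cL(W,p)$ contains $7$, and so has positive density by Chebotarev's theorem. Given $\epsilon>0$, choose $B$ such that all integers outside a set of density less than $\epsilon$ have a prime factor $q\le B$ in $\cL(W,11)$. By Hasse's bound, such a $q$ lies in $\cL(W,p)$ for every $p>2\sqrt B$. For each of the finitely many smaller $p$, the integers with no prime factor in $\cL(W,p)$ have density zero. By Lemma~\ref{lem:div}, the $D$ admitting a solution attached to $W$, for any $p$, have upper density at most $\epsilon$.
\end{proof}

%======================================================================
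\section{Small Exponents}\label{S:small}

It remains to prove Theorem~\ref{thm:main}(a). Let $D$ be as in that statement and put $a=Dy^2$, so that $9\mid a$. By part (b), we need only consider $n=5,6,7,8,9$.

\subsection{The exponents $6$, $7$, $8$, $9$}
Here \eqref{eqn:23n} has been completely solved; see \cite{PSS}, \cite{Br1}, \cite{Br2}, \cite{Br3} and the list in \cite[\S1]{FNS}. In a non-trivial primitive solution, $|a|$ is one of
\[
3,\quad 13,\quad 71,\quad 1549034,\quad 2213459,\quad 15312283,\quad 21063928,\quad 30042907 .
\]
None of these is divisible by $9$.

\subsection{The exponent $5$}
Let $a^2+b^3=c^5$ and let $E$ be the Frey curve.

\begin{lem}\label{lem:five}
Some quadratic twist of $E$ is $5$-congruent to $288a1$.
\end{lem}
\begin{proof}
Since $9\mid a$, the curve $E$ has reduction type III at $3$, with conductor exponent $2$. Inertia at $3$ acts on $E[5]$ through a cyclic group of order $4$, which Frobenius inverts. So $E[5]$ is irreducible.

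A twist by $\pm1$ or $\pm2$ has conductor exponent $0$, $1$, $3$ or $5$ at $2$. For odd $c$ this is in \cite[Table~1]{FNS}, as the conductor depends only on $a$ and $b$. If $4\mid c$, then $v_2(j)<0$ and a twist has multiplicative reduction. If $c\equiv2\pmod4$, a twist has a $2$-adic model $Y^2+2XY=X^3-4X^2+32k$ with $k$ odd. This has type II$^*$ and exponent $3$.

By modularity and level lowering \cite{Ri}, the $5$-torsion of the twist arises from a newform of level $9$, $18$, $72$ or $288$. By \cite{Cr}, these newforms are $288a$, its twist by $-3$, and the twists by $-3$ of the newforms of levels $24$, $32$ and $96$. For the last group, inertia at $3$ has no element of order $4$.
\end{proof}

The curve $288a1$ is $2$-isogenous to a quadratic twist of $Y^2=X^3-3X$, and $2$ is a non-square modulo $5$. So, for some $\epsilon=\pm1$, a twist of $E$ is symplectically $5$-congruent to $E_\epsilon:Y^2=X^3+3\epsilon X$. Put
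\[
H(t)=t^6+22t^5-165t^4-220t^3-825t^2+550t+125 .
\]
With $t=\epsilon V^2/(3U^2)$, the form $h=-\epsilon(3U^2)^6H(t)$ is Edwards' icosahedral form $h_3$ or $h_4$; see \cite{Ed} or \cite[Table~1]{SS}. Let $f$, $g$ be its covariants, so that $f^2+g^3+h^5=0$. Over $\Qbar$, the family $Y^2=X^3+3gX-2f$ is the universal curve with full level $5$ structure, and its fibre at $(U:V)=(0:1)$ is $E_\epsilon$. It therefore parametrizes the curves symplectically $5$-congruent to $E_\epsilon$; compare \cite{RS}.

Computing $f$, we find that for some $t\in\pm3\Q^{\times2}$,
\begin{equation}\label{eqn:j5}
j(E)-1728=-\frac{256\,t\,(R_0R_1R_2R_3R_4)^2}{H^5},
\end{equation}
where
\begin{gather*}
R_0=t^2+10t+45,\qquad R_1=t^2-5,\qquad R_2=9t^2+10t+5,\\
R_3=5t^4-20t^3+94t^2-20t+5,\qquad R_4=t^4-20t^3+470t^2-500t+625 .
\end{gather*}
The values $t=0,\infty$ do not occur, because $a\ne0$. This factorization appears in \cite[\S6.4]{SS}. As there, we use one factor to descend to curves of genus $1$.

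\begin{lem}\label{lem:R0}
$R_0(t)$ is a square or $5$ times a square.
\end{lem}
\begin{proof}
Let $q>5$ be a prime with $v_q(R_0)$ odd. Then $t$ is $q$-integral and $v_q(R_0)>0$. As $R_0=(t+5)^2+20$, we get $\leg{-5}q=1$, and so $q\nmid D$. At the root $-5+2\sqrt{-5}$ of $R_0$, the polynomials $R_1,\dots,R_4,H$ take the values
\[
-20\sqrt{-5},\quad -160\sqrt{-5},\quad -2560(5+2\sqrt{-5}),\quad -12800\sqrt{-5},\quad 512000 .
\]
These values, and the root itself, are units away from $30$. Hence \eqref{eqn:j5} gives $v_q(R_0)=v_q(a)=2v_q(y)$, a contradiction.

Since $v_3(t)$ is odd, $v_3(R_0)$ is even unless $v_3(t)=1$. In that case \eqref{eqn:j5} gives $v_3(j-1728)=3$, whereas $9\mid a$ gives $v_3(j-1728)\ge7$. So $R_0$ is $1$, $2$, $5$ or $10$ times a square. It is a norm from $\Q(\sqrt{-5})$, which excludes $2$ and $10$.
\end{proof}

By Lemma~\ref{lem:R0}, for some $k\in\{\pm3,\pm15\}$ the curve
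\[
C_k:\ Y^2=X(X^2+10kX+45k^2)
\]
has a rational point with $X=kt\ne0$. We show that this is impossible by descent via the $2$-isogeny to $C_k':Y^2=X(X^2-5kX-5k^2)$.

Modulo squares, a non-zero $X$-coordinate lies in $\langle3,5\rangle$ on $C_k$ and in $\langle-1,3,5\rangle$ on $C_k'$. Over $\Q_5$, each quadratic factor is dominated by its first or its last term, so $X$ is $1$ or $5$ times a square. This leaves $\{1,5\}$ on $C_k$ and $\{\pm1,\pm5\}$ on $C_k'$. On $C_k'$ we now know that $v_3(X)$ is even. The quadratic factor is then dominated $3$-adically by $X^2$ or by $-5k^2$, and both are squares in $\Q_3$. This leaves $\{1,-5\}$. Both descent maps thus have image of order $2$, so $C_k$ has rank $0$.

Finally, $\#C_k(\F_{11})$ is $8$ or $16$, the only rational point of order $2$ is $(0,0)$, and $45k^2$ is not a square. Hence $C_k(\Q)=\{O,(0,0)\}$. This completes the proof of Theorem~\ref{thm:main}.

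%======================================================================
\end{document}
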